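\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\inte}{\operatorname{int}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Branch Sets in Dimension Three are Graph-like]{Branch Sets of Open and Discrete Maps in Dimension Three are Graph-like}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the branch set of an open and discrete map between $3$-manifolds is a $1$-manifold outside a closed totally disconnected set. Along this $1$-manifold the map is locally the orbit map of a cyclic group. Conversely, every continuum of this kind is homeomorphic to the branch set of an open and discrete map $\bS^3\to\bS^3$. The map can be taken quasiregular exactly when the continuum has bounded width, a combinatorial condition. This determines the homeomorphism types of connected branch sets in dimension three, and so answers a part of a question of Heinonen.
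\end{abstract}

\maketitle

\section{Introduction}

A continuous map $f\colon M\to N$ between $n$-manifolds is \emph{open and discrete} if it takes open sets to open sets and has discrete fibers. Its \emph{branch set} $B_f$ consists of the points that have no neighborhood on which $f$ is injective. The main examples in analysis are the nonconstant \emph{$K$-quasiregular} maps, that is, the continuous maps of class $W^{1,n}_{\mathrm{loc}}$ with
\[
\|Df\|^n\le K\det Df\quad\text{almost everywhere}.
\]
They are open and discrete by a theorem of Reshetnyak; see \cite{Rickman}.

For $n=2$, Sto\"ilow's theorem says that $B_f$ is discrete and that $f$ looks like $z\mapsto z^k$ near each branch point. For $n\ge3$ the basic general fact is the bound $\dim B_f\le n-2$ of \v Cernavskii and V\"ais\"al\"a \cite{Cernavskii,Vaisala}. In his ICM address \cite[Section 3]{Heinonen}, Heinonen asked for a description of the geometry and the topology of the sets that occur as branch sets of quasiregular maps.

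The known local descriptions assume that $f(B_f)$ is tame. If it lies in a plane of codimension two, then $f$ is locally equivalent to a winding map \cite{CH,MRV}. If it lies in a simplicial $(n-2)$-complex, then $f$ is locally equivalent to a piecewise linear map. This is due to Martio and Srebro \cite{MS} for $n=3$ and to Luisto and Prywes \cite{LP} in general. Tameness can fail badly: Heinonen and Rickman \cite{HR} constructed quasiregular maps of $\bS^3$ whose branch sets contain wild Cantor sets. Without tameness, Aaltonen and Pankka \cite{AP} proved that the local monodromy is perfect wherever $f(B_f)$ has dimension below $n-2$. For quasiregular maps there are also bounds on the Hausdorff dimension of $B_f$ \cite{Sarvas,BH}. The recent survey \cite{DPT} records that the structure of $B_f$ is not understood even for $n=3$.

Our first theorem is a three-dimensional form of Sto\"ilow's theorem, and it has no tameness hypothesis. We call $f$ \emph{cyclic} on an open set $U$ if the fibers of $f|_U$ are the orbits of a finite cyclic group of homeomorphisms of $U$ that fixes $B_f\cap U$ pointwise and acts freely elsewhere.

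\begin{theorem}\label{thm:structure}
Let $f$ be an open and discrete map between $3$-manifolds. Then $B_f$ is the disjoint union of a closed totally disconnected set $D_f$ and a $1$-manifold $A_f$, and $f$ is cyclic on a neighborhood of each point of $A_f$.
\end{theorem}

In particular, a branch set in dimension three cannot contain a solenoid, a pseudo-arc, a Sierpi\'nski gasket, or the product of a Cantor set and an interval. The arcs in $A_f$ can be wild \cite{Montesinos}, so a cyclic map need not be equivalent to a winding map.

A compact metric space $X$ is \emph{graph-like} if it has a closed totally disconnected subset $D$ such that $X\setminus D$ is a $1$-manifold; compare \cite{TV,EGP}. The next theorem shows that Theorem \ref{thm:structure} is sharp. We call $X$ \emph{purely one-dimensional} if $\dim X=1$ and no nonempty open subset of $X$ is totally disconnected. Every one-dimensional continuum has this property.

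\begin{theorem}\label{thm:top}
A purely one-dimensional compact metric space is homeomorphic to the branch set of an open and discrete map $\bS^3\to\bS^3$ if and only if it is graph-like.
\end{theorem}

Quasiregular maps satisfy exactly one further restriction. If $X$ is graph-like, we may enlarge $D$ so that each component of $X\setminus D$ is an open arc with two distinct endpoints in $D$. We then call $D$ a \emph{vertex set} and these arcs the \emph{edges}. An edge \emph{leaves} a set $C\subset D$ if exactly one of its endpoints is in $C$. We say that $X$ has \emph{bounded width} if there are a vertex set $D$, a number $m$, and finite partitions $\cP_0=\{D\},\cP_1,\cP_2,\dots$ of $D$ into clopen sets such that
\begin{itemize}
\item the mesh of $\cP_j$ tends to zero,
\item each member of $\cP_j$ is a union of at most $m$ members of $\cP_{j+1}$, and
\item at most $m$ edges leave each member of each $\cP_j$.
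\end{itemize}
This is an analogue of the carving width of Seymour and Thomas \cite{ST}.

\begin{theorem}\label{thm:qr}
A purely one-dimensional compact metric space is homeomorphic to the branch set of a quasiregular map $\bS^3\to\bS^3$ if and only if it is graph-like and has bounded width.
\end{theorem}

In both theorems the condition is necessary for all branch sets, and the realizing map can be taken to have degree seven. An interval, any finite connected graph with an edge, and the end compactification of the binary tree are branch sets of quasiregular maps. The Hawaiian earring and the one-point compactification of the square grid are graph-like but do not have bounded width.

The necessity of bounded width comes from a geometric estimate. Call arcs \emph{independent} if no two of them have a common subarc.

\begin{theorem}\label{thm:crossing}
For all $K$ and $d$ there is a number $m(K,d)$ with the following property. Let $f\colon B(x,3r)\to\R^3$ be $K$-quasiregular and at most $d$-to-one. Then $B_f$ contains at most $m(K,d)$ independent arcs that join $\overline B(x,r)$ to $\partial B(x,2r)$.
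\end{theorem}

The method of Theorem \ref{thm:structure} also gives information in every dimension.

\begin{theorem}\label{thm:high}
Let $f$ be an open and discrete map between $n$-manifolds, $n\ge3$, and let $E\subset B_f$ be a topological $(n-2)$-cell. Then every point of a dense open subset of $E$ has a neighborhood $U$ on which $f$ is cyclic and for which $B_f\cap U=E\cap U$.
\end{theorem}

These results do not settle all of Heinonen's question. We classify branch sets up to homeomorphism, and not their embeddings or their metrics. We also do not address the question of Church and Hemmingsen \cite{CH} whether a branch set in dimension three can have a totally disconnected open part. This is the only case left out of Theorems \ref{thm:top} and \ref{thm:qr}.

The main step is in Section \ref{sec:index}. If the local index equals $k$ on a set $Z$, then Alexander duality shows that $f$ multiplies all linking numbers with $Z$ by $k$. Hence $f$ lifts to an abelian covering of the complement of $f(Z)$. When $Z$ contains a continuum, this covering already has $k$ sheets, and so it is $f$ itself. Alexander duality was used to control abelian monodromy in \cite{AP}. Maps that are injective over their branch values were studied under the name Montgomery--Samelson coverings; see \cite{Reddy}. Section \ref{sec:qr} proves Theorem \ref{thm:crossing} by a blow-up argument. Section \ref{sec:reverse} constructs the maps in Theorems \ref{thm:top} and \ref{thm:qr} by nesting piecewise linear models, as Heinonen and Rickman did in \cite{HR}.

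\section{Preliminaries}

Manifolds are metrizable, and they have no boundary until Section \ref{sec:reverse}. A \emph{continuum} is a compact connected metric space with more than one point.

\subsection{Normal neighborhoods}
Let $f$ be open and discrete. We use the following facts from \cite{Vaisala} and \cite[Section I.4]{Rickman}. The branch set is closed and has dimension at most $n-2$, so it separates no domain. The local index $i(x,f)\ge1$ is upper semicontinuous, and $i(x,f)\ge 2$ exactly on $B_f$.

If $V$ is a small open ball centered at $f(x)$, the component $U$ of $f^{-1}(V)$ containing $x$ is a \emph{normal neighborhood} of $x$. The map $f\colon U\to V$ is proper, it has degree $i(x,f)$ for suitable orientations, and $x$ is the only preimage of $f(x)$ in $U$. The local indices in each fiber of $f|_U$ add up to the degree, and $f(B_f\cap U)$ separates no subdomain of $V$. As $V$ shrinks, the normal neighborhoods form a basis at $x$. If $V'\subset V$ is a smaller concentric ball, then $U\cap f^{-1}(V')$ is the corresponding normal neighborhood.

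\subsection{Algebraic topology}
We write $H_*$ for singular homology and $H_c^*$ for \v Cech cohomology with compact supports. Coefficients are integers unless stated otherwise. For an open subset $W$ of a locally compact space $Z$ there is an exact sequence
\[
H_c^{q-1}(Z\setminus W)\to H_c^q(W)\to H_c^q(Z)\to H_c^q(Z\setminus W).
\]
If $Z$ is closed in an oriented $n$-manifold $U$, then cap product with the orientation class gives an isomorphism, with any coefficients,
\begin{equation}\label{eq:duality}
H_c^{n-2}(Z)\cong H_2(U,U\setminus Z).
\end{equation}
It is natural for inclusions of open subsets of $U$; see \cite[Chapter VIII]{Dold}. If $U$ is contractible, the right side is $H_1(U\setminus Z)$. If $f\colon U\to V$ is proper of degree $k$ and $Z=f^{-1}(Z')$ for a closed set $Z'$, then naturality of the cap product gives
\begin{equation}\label{eq:projection}
f_*(f^*\alpha\frown[U])=k\,(\alpha\frown[V]),\qquad \alpha\in H_c^{n-2}(Z').
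\end{equation}

\subsection{Graph-like spaces}
We use four standard facts about continua; see \cite[Chapters IV, V and VIII]{Nadler}. Every open subset of a continuum, if nonempty, contains a continuum. Any two points of a continuum lie in a subcontinuum that is \emph{irreducible}, that is, minimal among the subcontinua containing both. Two points in different components of a compact metric space are separated by a clopen set. The fourth fact is the following.

\begin{lemma}\label{lem:arcwise}
If every subcontinuum of a continuum $E$ has nonempty interior in $E$, then $E$ is arcwise connected. In particular, every continuum in a graph-like space is arcwise connected.
\end{lemma}

\begin{proof}
A continuum that is not locally connected contains a continuum of convergence, which is nowhere dense. So $E$ is locally connected, and hence arcwise connected. In a graph-like space $X$, every continuum meets $X\setminus D$ and therefore contains an open arc that is open in $X$.
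\end{proof}

Let $X$ be graph-like and let $\varepsilon>0$. Cover $D$ by finitely many disjoint open sets of diameter less than $\varepsilon$. The rest of $X$ is a compact subset of $X\setminus D$. So all but finitely many components of $X\setminus D$ have diameter less than $\varepsilon$. Each end of a noncompact component accumulates on a connected subset of $D$, and so converges to a point. We obtain a vertex set by adding at most two points of each component to $D$. Only finitely many edges leave a given clopen subset of a vertex set.

We need the following version of Menger's theorem; compare \cite{TV,EGP}.

\begin{lemma}\label{lem:menger}
Let $D_0$ and $D_1$ be disjoint closed subsets of a vertex set $D$. Suppose that at least $m$ edges leave every clopen set $C$ with $D_0\subset C\subset D\setminus D_1$. Then $X$ contains $m$ independent arcs from $D_0$ to $D_1$.
\end{lemma}

\begin{proof}
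Take finite clopen partitions of $D$ with mesh tending to zero. The members of the $j$th partition and the edges between distinct members form a finite graph. For large $j$, Menger's theorem gives $m$ edge-disjoint paths in this graph from members meeting $D_0$ to members meeting $D_1$. Let $Y_{j,l}\subset X$ be the union of the edges and the members on the $l$th path.

Along a subsequence, each $Y_{j,l}$ converges in the Hausdorff metric to a continuum $Y_l$ that meets $D_0$ and $D_1$. Edges are open in $X$, so each edge meets at most one $Y_l$. Lemma \ref{lem:arcwise} gives an arc from $D_0$ to $D_1$ in each $Y_l$.
\end{proof}

\section{Sets of constant local index}\label{sec:index}

The following proposition is the basis of the paper. Here $n\ge3$, and $\R^n$ counts as an open ball.

\begin{proposition}\label{prop:cyclic}
Let $f\colon U\to V$ be a proper open and discrete map of degree $k\ge2$ from a connected oriented $n$-manifold onto an open ball. Let $V'\subset V$ be an open ball such that $U'=f^{-1}(V')$ is connected and $H_1(U')\to H_1(U)$ is zero. Let $Z\subset U$ be a closed set on which $i(\cdot,f)=k$. Suppose that the image of
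\[
H_c^{n-2}(Z\cap U';\Z/k)\to H_c^{n-2}(Z;\Z/k)
\]
contains an element of order $k$. Then $f$ is cyclic on $U'$ and $B_f\cap U'=Z\cap U'$.
\end{proposition}

\begin{proof}
Put $Z'=f(Z)$. The indices in a fiber add up to $k$, so $f^{-1}(Z')=Z$ and $f\colon Z\to Z'$ is a homeomorphism. Thus $f^*$ is an isomorphism on $H_c^{n-2}$, and \eqref{eq:duality} and \eqref{eq:projection} give
\[
f_*H_2(U,U\setminus Z)=k\,H_2(V,V\setminus Z').
\]
A loop in $U'\setminus Z$ is null-homologous in $U$, so its class in $H_1(U\setminus Z)$ is the boundary of a class in $H_2(U,U\setminus Z)$. Its image under $f$ is therefore divisible by $k$ in $H_1(V\setminus Z')$. In other words, the natural homomorphism
\[
\chi\colon\pi_1(V'\setminus Z')\to H_1(V\setminus Z';\Z/k)
\]
vanishes on $f_*\pi_1(U'\setminus Z)$.

Let $G$ be the image of $\chi$. By duality it is isomorphic to the image in the statement, so it has an element of order $k$. Let $p\colon Y\to V'\setminus Z'$ be the connected regular covering with group $G$ defined by $\chi$. The set $U'\setminus Z$ is connected, and we have just shown that $f$ lifts to a map
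\[
\tilde f\colon U'\setminus Z\to Y .
\]
This map is open and proper, hence surjective. It therefore maps each fiber of $f$, which has at most $k$ points, onto a fiber of $p$, which has $|G|\ge k$ points. It follows that $G\cong\Z/k$ and that $\tilde f$ is bijective. So $\tilde f$ is a homeomorphism.

Thus $f$ has no branch points in $U'\setminus Z$, and its fibers there are the orbits of a free action of $G$. Extend each $\tau\in G$ by the identity on $Z\cap U'$. If $u_j\to z\in Z\cap U'$, then $f(\tau u_j)\to f(z)$. Since $f$ is proper and $z$ is the only preimage of $f(z)$, we get $\tau u_j\to z$. So the extension is continuous.
\end{proof}

Every point $x$ has arbitrarily small normal neighborhoods $U\supset U'$ for which $H_1(U')\to H_1(U)$ is zero: choose $U'$ inside an open cell contained in $U$. We apply the proposition to such pairs.

\begin{proof}[Proof of Theorem \ref{thm:high}]
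In any nonempty open subset of $E$, take a point where the index is smallest. By upper semicontinuity, the index is constant on $E$ near this point. So the interior points $x$ of $E$ near which $i(\cdot,f)|_E$ is constant form a dense open subset of $E$.

Let $x$ be such a point and let $k=i(x,f)$. Choose $U\supset U'$ so small that $Z=E\cap U$ misses $\partial E$ and has constant index. The map
\[
H_c^{n-2}(Z\cap U';\Z/k)\to H_c^{n-2}(E\setminus\partial E;\Z/k)\cong\Z/k
\]
is onto and factors through $H_c^{n-2}(Z;\Z/k)$. So Proposition \ref{prop:cyclic} applies.
\end{proof}

In dimension three, any continuum can play the role of the cell.

\begin{lemma}\label{lem:irreducible}
Let $f$ be an open and discrete map between $3$-manifolds. Let $E\subset B_f$ be a continuum of constant index $k$ that is irreducible between points $a\ne b$. Then $E$ is an arc from $a$ to $b$. Each point of $E\setminus\{a,b\}$ has a normal neighborhood on which $f$ is cyclic and in which $B_f$ coincides with $E$.
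\end{lemma}

\begin{proof}
We use coefficients in $\Z/k$. Put $E^\circ=E\setminus\{a,b\}$. Let $\xi\in H_c^1(E^\circ)$ be the coboundary of the function on $\{a,b\}$ with values $0$ at $a$ and $1$ at $b$. Since $E$ is connected, only constant functions have zero coboundary. So $\xi$ has order $k$.

Let $W\subset E^\circ$ be open and nonempty. By irreducibility, $a$ and $b$ lie in different components of the compact set $E\setminus W$. So our function extends to a locally constant function on $E\setminus W$. The coboundary of this extension is a class in $H_c^1(W)$ that maps to $\xi$.

Given $x\in E^\circ$, choose $U\supset U'$ with $a,b\notin U$. Put $Z=E\cap U$ and $W=E\cap U'$. The class just constructed has order $k$ in $H_c^1(Z)$, since it maps to $\xi$. Proposition \ref{prop:cyclic} gives the last assertion of the lemma. In particular, $E^\circ$ is open in $B_f$.

Every subcontinuum of $E$ contains an irreducible continuum, to which the same argument applies. So every subcontinuum of $E$ has nonempty interior in $E$. By Lemma \ref{lem:arcwise}, $E$ contains an arc from $a$ to $b$, and by irreducibility it equals this arc.
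\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Let $A_f$ be the set of branch points that have a normal neighborhood on which $f$ is cyclic and in which $B_f$ is a $1$-manifold. It is open in $B_f$, so $D_f=B_f\setminus A_f$ is closed.

Suppose that $D_f$ contains a continuum. The index is constant on this continuum near a point where it is smallest. So $D_f$ contains a continuum of constant index, and hence an irreducible one. By Lemma \ref{lem:irreducible} this continuum meets $A_f$, a contradiction. Thus $D_f$ is locally compact and contains no continuum, so it is totally disconnected.
\end{proof}

From now on $A_f$ and $D_f$ denote the sets defined in this proof. The index is locally constant on $A_f$.

\section{Branch sets of quasiregular maps}\label{sec:qr}

Let $\cF(K,d)$ be the class of $K$-quasiregular maps from domains in $\R^3$ to $\R^3$ that are at most $d$-to-one. The class is invariant under orientation-preserving similarities of the domain and the target.

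\subsection{Limits and meridians}
The first lemma is standard.

\begin{lemma}\label{lem:compact}
Let $f_j\in\cF(K,d)$ be defined on $B(0,R_j)$, where $R_j\to R\in(1,\infty]$. After composition with similarities of the target, a subsequence converges locally uniformly in $B(0,R)$ to a map $g\in\cF(K,d)$. Along this subsequence the following hold.
\begin{enumerate}
\item Each point $x$ has a neighborhood on which $f_j$ is at most $i(x,g)$-to-one for large $j$.
\item A compact set that misses $B_g$ misses $B_{f_j}$ for large $j$, and each point of $B_g$ is a limit of points of $B_{f_j}$.
\item If $R=\infty$, then $g$ is proper.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize so that $f_j(0)=0$ and the maximum of $|f_j|$ on $\overline B(0,1)$ is $1$. Fix $1<\rho<\rho'<R$, and let $\Lambda$ be the maximum of $|f_j|$ on $\overline B(0,\rho)$. Suppose $\Lambda>2$. Since $f_j$ is open, there is a path from $\overline B(0,\rho)$ to $\partial B(0,\rho')$ on which $|f_j|>\Lambda/2$. The family of paths in $B(0,\rho')$ that join it to $\overline B(0,1)$ has modulus at least $c(\rho,\rho')>0$. By the $K_O$-inequality \cite[Theorem II.2.4]{Rickman}, this modulus is at most $4\pi Kd\,(\log(\Lambda/2))^{-2}$. So $\Lambda$ is bounded.

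Bounded families of $K$-quasiregular maps are normal, and their limits are $K$-quasiregular \cite{Rickman}. The limit $g$ is nonconstant by the normalization. Stability of the degree gives $g\in\cF(K,d)$ and (1), and (1) gives the first half of (2). A locally injective $K$-quasiregular map of a ball in $\R^3$ is injective on a concentric ball whose relative radius depends only on $K$ \cite{MRV}. This gives the second half of (2). For (3), see \cite{HK}.
\end{proof}

Let $g$ be open and discrete on an open set $\Omega\subset\R^3$, and let $p\in A_g$. A small open subarc of $A_g$ around $p$ is open in $B_g$. A generator of its first compactly supported cohomology defines the \emph{meridian class}
\[
\Delta_p\in H_c^1(B_g)\cong H_2(\Omega,\Omega\setminus B_g),
\]
up to sign. It can be represented by a $2$-chain in any given neighborhood of $p$. Since $H_c^1(D_g)=0$, \emph{the meridian classes generate $H_2(\Omega,\Omega\setminus B_g)$}.

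An oriented arc $\gamma$ has an intersection number $\gamma\cdot\Delta$ with any $2$-chain $\Delta$ that misses its endpoints and whose boundary misses $\gamma$. A loop in a ball bounds a $2$-chain in that ball. We say that the loop \emph{spans} this chain, and that it \emph{links} $\gamma$ if the intersection number is nonzero. We use this term only when the endpoints of $\gamma$ lie outside the ball.

A relation in $H_2(\Omega,\Omega\setminus B_g)$ between given chains involves only a compact subset of $\Omega\setminus B_g$. So if $f_j\to g$ as in Lemma \ref{lem:compact}, then for large $j$ \emph{the same relation holds between the intersection numbers of these chains with any arc in $B_{f_j}$}, provided that its endpoints avoid the chains involved. We use this without further comment.

\begin{lemma}\label{lem:dichotomy}
Let $h\colon\R^3\to\R^3$ be a proper map in $\cF(K,d)$. Then one of the following holds.
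\begin{enumerate}
\item[(a)] The map $h$ is cyclic on $\R^3$, and $B_h$ is homeomorphic to a line or a circle.
\item[(b)] The classes $\Delta_q$ with $q\in A_h$ and $i(q,h)<d$ generate $H_c^1(B_h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the closed set of branch points of index $d$, and let $Z^+=Z\cup\{\infty\}$. For $p\in A_h\cap Z$, take a small open arc $I\subset A_h\cap Z$ around $p$.

Suppose that for some $p$ the two endpoints of $I$ lie in the same component of $Z^+\setminus I$. The space $B_h\cup\{\infty\}$ is graph-like, so by Lemma \ref{lem:arcwise} there is a simple closed curve $\Sigma\subset Z^+$. The map $h$ has degree $d$, and $H_c^1(\Sigma\cap\R^3;\Z/d)\cong\Z/d$. Proposition \ref{prop:cyclic}, applied to $\Sigma\cap\R^3$ with $U=U'=\R^3$, gives (a).

Otherwise, for each such $p$ a clopen subset of $Z^+\setminus I$ separates the endpoints of $I$. Then $\Delta_p$ restricts to zero in $H_c^1(Z)$, and so it comes from $H_c^1(B_h\setminus Z)$. That group is generated by the classes $\Delta_q$ with $q\in A_h\setminus Z$. This gives (b).
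\end{proof}

An \emph{$L$-loop for $(f,x,s)$} is a loop in $B(x,s)$ of length less than $Ls$ whose distance from $B_f$ is greater than $s/L$. Here $L\ge1$.

\begin{lemma}\label{lem:loop}
There is $L=L(K,d)$ with the following property. Let $h\in\cF(K,d)$ be cyclic on its domain $\Omega$. Suppose that $h(\Omega)$ is a ball or $\R^3$ and that $B_h$ is a $1$-manifold. If $x\in B_h$ and $B(x,2s)\subset\Omega$, then some $L$-loop for $(h,x,s)$ is not null-homologous in $\Omega\setminus B_h$.
\end{lemma}

\begin{proof}
We may take $x=0$ and $s=1$. Suppose that $h_l\colon\Omega_l\to\R^3$ is a counterexample for $L=l$. By Lemma \ref{lem:compact} we may assume that $h_l\to h$ in $B(0,2)$, and then $0\in B_h$. Let $U\subset B(0,1)$ be a normal neighborhood of $0$ for $h$. Over $h(U)\setminus h(B_h\cap U)$, the map $h|_U$ is a connected covering with at least two sheets. So there is a loop $\beta$ in this set with a lift that is not closed. Some power $\beta^q$, $q\ge1$, lifts to a loop $\nu$ in $U$.

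For large $l$, the maps $h_l$ are injective on fixed small balls covering these lifts. Hence $\beta$ has a lift under $h_l$ that is not closed. Moreover, every point of a fixed neighborhood of $\beta$ has a preimage outside $B_{h_l}$. As $h_l$ is cyclic, this neighborhood misses $h_l(B_{h_l})$.

Off its branch set, $h_l$ is an abelian covering. So $\beta$ is nonzero in
\[
H_1\big(h_l(\Omega_l)\setminus h_l(B_{h_l})\big)\cong H_c^1(B_{h_l}).
\]
This group is torsion-free, and $h_l\circ\nu$ represents $q[\beta]$ for large $l$. Therefore $\nu$ is not null-homologous in $\Omega_l\setminus B_{h_l}$. A fixed polygonal approximation of $\nu$ is an $l$-loop for all large $l$, a contradiction.
\end{proof}

\subsection{Arcs crossing an annulus}

\begin{proof}[Proof of Theorem \ref{thm:crossing}]
We use induction on $d$. For $d=1$ the branch set is empty. Suppose that the theorem holds for $d-1$ and fails for $d$. Then there are maps $f_j\in\cF(K,d)$ on $B(0,3)$ whose branch sets contain $j$ independent arcs crossing the annulus $\Omega=\{1<|x|<2\}$. We may assume that the endpoints of the arcs lie on $\partial\Omega$ and that $f_j\to g$. We pass to further subsequences freely. Let $L$ be as in Lemma \ref{lem:loop}.

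\emph{Step 1: many arcs link one meridian.}
Each arc has intersection number $\pm1$ with the sphere $\{|x|=3/2\}$. In $H_2(\Omega,\Omega\setminus B_g)$, this sphere is a finite sum of meridian classes. So there are a point $p\in A_g\cap\Omega$ and subfamilies $\Gamma_j$ of the arcs, with $\#\Gamma_j\to\infty$, such that $\gamma\cdot\Delta_p\ne0$ for all $\gamma\in\Gamma_j$.

Since $\Delta_p$ can be represented arbitrarily near $p$, the arcs of $\Gamma_j$ come arbitrarily near $p$ as $j\to\infty$. The set $A_{f_j}$ is dense in every arc of $B_{f_j}$. So we can choose $x_j\in A_{f_j}$ with $x_j\to p$.

\emph{Step 2: choice of scale.}
Call a small $s>0$ \emph{good for $j$} if some $L$-loop for $(f_j,x_j,s)$ links every arc of $\Gamma_j$.

Apply Lemma \ref{lem:loop} to $g$ on a normal neighborhood of $p$. If $s$ is small, then $B_g\cap B(p,s)$ lies in a single subarc of $A_g$. So the lemma gives an $L$-loop for $(g,p,s)$ that spans a nonzero multiple of $\Delta_p$. Hence each fixed small $s$ is good for all large $j$.

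On the other hand, fix a large $j$. Near $x_j$ the set $B_{f_j}$ is an arc, so at most one of the independent arcs passes through $x_j$. The others miss $B(x_j,s)$ for small $s$, and such $s$ are not good for $j$. Consequently there are $s_j\to0$ such that $s_j$ is good for $j$ and $s_j/2$ is not.

\emph{Step 3: the blow-up.}
Put $h_j(w)=f_j(x_j+s_jw)$, and rescale the arcs of $\Gamma_j$ in the same way. Their endpoints tend to infinity. By Lemma \ref{lem:compact} we may assume that $h_j$ converges, after normalization, to a proper map $h\colon\R^3\to\R^3$ with $0\in B_h$. The loops witnessing that $s_j$ is good have bounded length after rescaling, so we may assume that they converge to a loop $\nu$. By Lemma \ref{lem:compact}(2), $\nu$ misses $B_h$. For large $j$ it links every arc of $\Gamma_j$. We now apply Lemma \ref{lem:dichotomy}.

In case (b), $\nu$ spans a finite sum of classes $\pm\Delta_q$ with $i(q,h)<d$. For one such $q$, unboundedly many arcs of $\Gamma_j$ have nonzero intersection number with $\Delta_q$. Choose $r$ so that $h_j$ is at most $(d-1)$-to-one on $B(q,3r)$ for large $j$, and represent $\Delta_q$ in $B(q,r)$. These arcs then contain independent subarcs joining $\overline B(q,r)$ to $\partial B(q,2r)$. This contradicts the induction hypothesis.

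In case (a), $H_c^1(B_h)\cong\Z$ is generated by $\Delta_0$. Since $\nu$ spans a multiple of $\Delta_0$, we have $\gamma\cdot\Delta_0\ne0$ for all $\gamma\in\Gamma_j$ and large $j$. Lemma \ref{lem:loop} gives an $L$-loop for $(h,0,1/2)$ that spans a nonzero multiple of $\Delta_0$. For large $j$ it is an $L$-loop for $(h_j,0,1/2)$ and it links every arc of $\Gamma_j$. So $s_j/2$ is good for $j$, again a contradiction.
\end{proof}

\subsection{Bounded width}

\begin{proposition}\label{prop:width}
The branch set of a nonconstant quasiregular map $f\colon\bS^3\to\bS^3$ is graph-like and has bounded width.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:structure}, $B_f$ is graph-like. Fix a vertex set $D$. Apply Theorem \ref{thm:crossing} in stereographic coordinates. We obtain $m\ge1$ and $r_0>0$ such that, for $r\le r_0$, at most $m$ independent arcs of $B_f$ join a spherical ball $\overline B(x,r)$ to the complement of $B(x,3r)$. In particular, at most $m$ edges end at any vertex. By Lemma \ref{lem:menger} there are clopen sets $C(x,r)\subset D$, each left by at most $m$ edges, with
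\[
D\cap\overline B(x,r)\subset C(x,r)\subset B(x,3r).
\]

We claim that there is $b_0$ such that every clopen set $C$ left by $b>b_0$ edges splits into two clopen sets, each left by at most $b-m$ edges. For each edge leaving $C$, put a unit mass at its endpoint in $C$. Assume $b\ge2m$. Since each point has mass at most $m$, there is a largest $\rho\in\{r_0,r_0/2,r_0/4,\dots\}$ such that every ball of radius $3\rho$ has mass at most $b/2$. Either $\rho=r_0$, or some ball of radius $6\rho$ has mass greater than $b/2$. In both cases some ball $\overline B(x,\rho)$ has mass at least $cb$, where $c\in(0,1/2)$ depends only on $r_0$. So $C\cap C(x,\rho)$ has mass between $cb$ and $b/2$. This set and its complement in $C$ are each left by at most $(1-c)b+m$ edges. The claim follows with $b_0=2m/c$.

Choose a sequence $C_1,C_2,\dots$ of sets $C(x,r)$ that separates the points of $D$. Start with $\cP_0=\{D\}$, and suppose that at most $b_0$ edges leave each member of $\cP_{j-1}$. Split each member along $C_j$. At most $b_0+m$ edges leave each resulting part. Split once more, using the claim, every part left by more than $b_0$ edges. This defines $\cP_j$. Each member has been divided into at most four parts, and at most $b_0$ edges leave each of them. The mesh tends to zero by compactness, because the sets $C_j$ separate points.
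\end{proof}

Theorem \ref{thm:structure} and Proposition \ref{prop:width} prove that the conditions in Theorems \ref{thm:top} and \ref{thm:qr} are necessary.

\section{Reverse implication}\label{sec:reverse}

In this section the manifolds are oriented and may have boundary. All models and all homeomorphisms between them are piecewise linear and preserve orientation.

\subsection{Covers with seven sheets}
Let $F\colon\tilde W\to W$ be a seven-sheeted branched cover between compact connected $3$-manifolds, branched over a properly embedded graph $\Gamma$. We allow closed curves in $\Gamma$. We call $F$ \emph{admissible} if
\begin{itemize}
\item the monodromy around each edge of $\Gamma$ is a $3$-cycle,
\item each interior vertex of $\Gamma$ is trivalent, and its three meridians act as $(123)$, $(134)$, $(142)$ for some numbering of the sheets, and
\item the monodromy group is transitive.
\end{itemize}
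The three displayed cycles have trivial product, read from left to right. By the Riemann--Hurwitz formula they define a four-sheeted cover $\bS^2\to\bS^2$, so they do occur at vertices of covers between manifolds. An admissible cover maps $B_F$ homeomorphically onto $\Gamma$. In our setting $W$ is simply connected, so the monodromy group is generated by $3$-cycles and therefore equals $A_7$.

A ball $P\subset\inte W$ is \emph{standard} if $\partial P$ meets $\Gamma$ transversally in six points and $F^{-1}(P)$ is a ball.

\begin{lemma}\label{lem:tree}
Take either three distinct points on edges of $\Gamma$, or two distinct vertices. There is a tree $T\subset\inte W$ that meets $\Gamma$ exactly in these points and whose small regular neighborhoods are standard balls.
\end{lemma}

\begin{proof}
Join a base point to the given points by paths off $\Gamma$. Changing a path conjugates the local monodromy at its end by an arbitrary element of $A_7$. So in the first case we can arrange that the three meridians act as $(123)$, $(345)$, $(567)$. In the second case we can arrange that the two vertex groups move the sets $\{1,2,3,4\}$ and $\{4,5,6,7\}$. By general position the paths form an embedded tree $T$.

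The graph $F^{-1}(T)$ is connected. Its Euler characteristic is $7-2-2-2=1$ in the first case and $7-3-3=1$ in the second. So it is a tree. The preimage of a derived neighborhood of $T$ is a regular neighborhood of this tree, and hence a ball.
\end{proof}

The same computation gives two admissible covers from a ball to a ball. The first, $g_0$, is branched over three parallel unknotted arcs with monodromies $(123)$, $(345)$, $(567)$. The second, $g\colon\tilde Q\to Q$, is branched over two separated tripods whose groups move $\{1,2,3,4\}$ and $\{4,5,6,7\}$. We regard $\tilde Q$ and $Q$ as polyhedral balls in $\R^3$.

Liu and Osserman \cite{LO} proved that the Hurwitz space of genus zero covers with marked branch values and one ramified point over each is irreducible. We need the following special case.

\begin{theorem}[Liu--Osserman]\label{thm:LO}
Let $u_1,u_2\colon\bS^2\to\bS^2$ be branched covers of degree seven, each with six branch values of $3$-cycle monodromy. Then there are orientation-preserving homeomorphisms $\tilde\phi,\phi$ of $\bS^2$ with $u_2\circ\tilde\phi=\phi\circ u_1$. The map $\phi$ can be chosen to induce any prescribed bijection between the branch values.
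\end{theorem}

We may take $\phi$ and $\tilde\phi$ piecewise linear, and they extend over balls by coning. Consequently, \emph{over a standard ball we may replace $F$ by a copy of $g$ or of $g_0$}. In the case of $g_0$ we may prescribe which pairs of the six points are joined by arcs. The new cover is admissible, it has the same domain and target, and it agrees with $F$ elsewhere. This is the principle behind the Montesinos move for simple covers.

\begin{lemma}\label{lem:reconnect}
Let $F\colon\tilde W\to W$ be admissible. Suppose that $\Gamma\cap\partial W$ is nonempty and is partitioned into pairs. Then there is an admissible cover $\tilde W\to W$, equal to $F$ near the boundary, that is branched exactly over disjoint arcs joining these pairs.
\end{lemma}

\begin{proof}
The graph $\Gamma$ has an even number of boundary points, so it has an even number of trivalent vertices. Enclose two of them in a standard ball by Lemma \ref{lem:tree}, and insert $g_0$. Repeating this removes all vertices.

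Next take any two interior points of $\Gamma$ and an auxiliary third point. Lemma \ref{lem:tree} and an insertion of $g_0$ let us cut $\Gamma$ at the first two points and rejoin the four ends in any way. The strand through the third point keeps its endpoints. By cutting next to two boundary points we can join them to each other. We do this for each prescribed pair in turn. Finally, the same operation merges each closed component into an arc without changing the endpoints of any arc.
\end{proof}

\subsection{Shells}
For each $m\ge8$ we choose a ball $K_m\subset\inte Q$ as follows. It is a regular neighborhood of a tree that meets the branch values of $g$ only in leaves. If $m$ is even, there are $m/2$ such leaves, all on edges. If $m$ is odd, there are $(m-3)/2$ on edges and one at a vertex. In either case at least three leaves lie on edges, and we arrange that three of them have meridians $(123)$, $(345)$, $(567)$.

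Then $\partial K_m$ contains exactly $m$ branch values, and the monodromy over $\partial K_m$ is $A_7$. Put $H_m=g^{-1}(K_m)$.

\begin{lemma}\label{lem:shell}
Let $m,m_1,\dots,m_r\ge8$. Suppose that the branch values on the disjoint union of $\partial K_m,\partial K_{m_1},\dots,\partial K_{m_r}$ are partitioned into pairs. For every sufficiently small $\lambda>0$ there are
\begin{itemize}
\item homotheties $\tilde\psi_l$ of ratio $\lambda$ that embed the sets $H_{m_l}$ disjointly in $\inte H_m$,
\item homotheties $\psi_l$ of ratio $\lambda$ that embed the balls $K_{m_l}$ disjointly in $\inte K_m$, and
\item an admissible cover $F\colon H_m\to K_m$,
\end{itemize}
with the following properties. The map $F$ equals $g$ near $\partial H_m$ and equals $\psi_l\circ g\circ\tilde\psi_l^{-1}$ on $\tilde\psi_l(H_{m_l})=F^{-1}(\psi_l(K_{m_l}))$. In the shell $K_m\setminus\bigcup_l\inte\psi_l(K_{m_l})$, its branch values are disjoint arcs joining the given pairs.
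\end{lemma}

\begin{proof}
The restriction of $g$ over $K_m$ is admissible. By Lemma \ref{lem:tree} and general position there are disjoint standard balls $P_1,\dots,P_r$ in $K_m$. Insert a copy of $g$ over each $P_l$, using homeomorphisms $\tilde Q\to g^{-1}(P_l)$ and $Q\to P_l$.

Any two orientation-preserving embeddings of a $3$-ball in the interior of a $3$-ball are ambient isotopic relative to the boundary \cite[Chapter 3]{RS}. So we can choose these homeomorphisms to be homotheties of ratio $\lambda$ on $H_{m_l}$ and $K_{m_l}$, respectively.

The resulting cover is admissible over the shell, because its monodromy over a boundary sphere is already $A_7$. Apply Lemma \ref{lem:reconnect} over the shell.
\end{proof}

We also need an outermost shell. Regard $\bS^3$ as the boundary of a large $4$-cube with $\tilde Q$ and $Q$ in one facet. This model is bi-Lipschitz equivalent to the round sphere. Extend $g$ over the complementary balls by Theorem \ref{thm:LO}. The proof of Lemma \ref{lem:shell} then works with $\bS^3\to\bS^3$ in place of $H_m\to K_m$, the balls $P_l$ being chosen in $Q$.

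\subsection{Construction of the maps}

\begin{proof}[Proof of Theorems \ref{thm:top} and \ref{thm:qr}]
It remains to prove sufficiency. Let $X$ be graph-like and purely one-dimensional. Take a vertex set $D$ and finite clopen partitions $\cP_0=\{D\},\cP_1,\dots$, each refining the previous one, with mesh tending to zero. If $X$ has bounded width, take them as in the definition.

\emph{Step 1: cutting $X$ into finite pieces.}
The members of the partitions, counted with their levels, are the nodes of a locally finite rooted tree $T$. Its space of ends is $D$. The \emph{gate} of a node other than the root is the midpoint of the segment joining it to its parent.

Define $\pi\colon X\to T\cup D$ to be the identity on $D$ and to map each edge homeomorphically onto the line in $T$ between its endpoints. An edge crosses the gate of $C$ exactly when it leaves $C$. The map $\pi$ is continuous because the diameters of the edges tend to zero.

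We modify $\pi$ so that every gate is crossed at least eight times. Every node $C$ contains an endpoint of an edge. Otherwise $C$ would be a totally disconnected open subset of $X$. So $C$, or one of its descendants, is left by an edge. Working down from the top of the tree, we can therefore partition the nodes other than the root into finite descending chains of consecutive nodes, such that an edge leaves the last node of each chain.

For each chain, take an edge that crosses the gate of its last node. Just below this crossing, insert a detour that runs up through all the gates of the chain and back, four times. Each gate gains exactly eight crossings. Only the detour of the chain containing $C$ passes the gate of $C$, and it occupies a compact subarc of an edge. So the new map $\pi$ is still continuous.

Let $m_C\ge8$ be the number of crossings at the gate of $C$. Identify these crossings with the branch values on $\partial K_{m_C}$. The gates cut $T$ into stars, one around each node. The preimage $X_C$ of the closed star around $C$ is a finite disjoint union of arcs. These arcs pair off the crossings at the gates of $C$ and of its children.

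\emph{Step 2: nesting the shells.}
For each node $C$, apply Lemma \ref{lem:shell} to this pairing, with $\lambda\le1/2$. At the root use the version for $\bS^3$. Composing the homotheties gives nested homothetic copies $H_C$ of $H_{m_C}$ in the domain and $K_C$ of $K_{m_C}$ in the target. Their diameters tend to zero with the level of $C$, and the copies on any one level are disjoint.

Define $f$ between $\partial H_C$ and the sets $H_{C'}$ of the children of $C$ by the rescaled shell map. These definitions agree on common boundaries. A remaining point of the domain is the intersection $\tilde v$ of the sets $H_C$ with $v\in C$, for a unique $v\in D$. Map it to the intersection of the corresponding balls $K_C$.

We have $f^{-1}(K_C)=H_C$ and $f(\inte H_C)=\inte K_C$ for every $C$. So $f$ is continuous and open at each point $\tilde v$. It is not injective near $\tilde v$, since it is generically seven-to-one on each $H_C$. Near any other point it is a piecewise linear branched cover. Thus $f\colon\bS^3\to\bS^3$ is open and discrete of degree seven. Its branch set consists of the points $\tilde v$ and the branch arcs in the shells.

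Map each $X_C$ homeomorphically onto the branch arcs in the shell of $C$, respecting endpoints, and map $v$ to $\tilde v$. This is a bijection $X\to B_f$, and it is continuous off $D$. If $v\in C$, then the points that $\pi$ sends below the gate of $C$ form a neighborhood of $v$, and this neighborhood is mapped into $H_C$. So the bijection is also continuous at $v$. As $X$ is compact, it is a homeomorphism. This proves Theorem \ref{thm:top}.

\emph{Step 3: quasiregularity.}
Suppose that $X$ has bounded width, with constant $m$. Then the data to which we apply Lemma \ref{lem:shell} take only finitely many values. Use the same model whenever the data agree, and use a single ratio $\lambda<1/m$ throughout. The set of points $\tilde v$ then has measure zero.

Let $f_j$ equal $f$ outside the sets $H_C$ of level $j$, and the rescaled map $g$ inside them. The domain and the target are always scaled by the same factor. So the derivatives of the piecewise linear maps $f_j$ lie in one finite set of linear maps with positive determinant. The maps $f_j$ are therefore uniformly Lipschitz, and they converge uniformly to $f$. Hence $f$ is Lipschitz, and almost everywhere its derivative lies in the same finite set. So $f$ is quasiregular. This proves Theorem \ref{thm:qr}.
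\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} M. Aaltonen and P. Pankka, \emph{Local monodromy of branched covers and dimension of the branch set}, Ann. Acad. Sci. Fenn. Math. 42 (2017); arXiv:1509.06617.

\bibitem{BH} M. Bonk and J. Heinonen, \emph{Smooth quasiregular mappings with branching}, Publ. Math. Inst. Hautes \'Etudes Sci. 100 (2004).

\bibitem{Cernavskii} A. V. \v Cernavskii, \emph{Finite-to-one open mappings of manifolds}, Mat. Sb. 65 (1964).

\bibitem{CH} P. T. Church and E. Hemmingsen, \emph{Light open maps on $n$-manifolds}, Duke Math. J. 27 (1960).

\bibitem{DPT} G. C. David, P. Pankka and J. T. Tyson, \emph{The Heinonen--Semmes problems after thirty years}, arXiv:2510.19179.

\bibitem{Dold} A. Dold, \emph{Lectures on Algebraic Topology}, Springer, 1972.

\bibitem{EGP} B. Espinoza, P. Gartside and M. Pitz, \emph{Graph-like compacta: characterizations and Eulerian loops}, J. Graph Theory 95 (2020).

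\bibitem{Heinonen} J. Heinonen, \emph{The branch set of a quasiregular mapping}, Proceedings of the ICM (Beijing, 2002), Vol. II; arXiv:math/0304333.

\bibitem{HK} J. Heinonen and P. Koskela, \emph{Weighted Sobolev and Poincar\'e inequalities and quasiregular mappings of polynomial type}, Math. Scand. 77 (1995).

\bibitem{HR} J. Heinonen and S. Rickman, \emph{Quasiregular maps $\bS^3\to\bS^3$ with wild branch sets}, Topology 37 (1998).

\bibitem{LO} F. Liu and B. Osserman, \emph{The irreducibility of certain pure-cycle Hurwitz spaces}, Amer. J. Math. 130 (2008).

\bibitem{LP} R. Luisto and E. Prywes, \emph{Open and discrete maps with piecewise linear branch set images are piecewise linear maps}, arXiv:1809.10874.

\bibitem{MRV} O. Martio, S. Rickman and J. V\"ais\"al\"a, \emph{Topological and metric properties of quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I 488 (1971).

\bibitem{MS} O. Martio and U. Srebro, \emph{On the local behavior of quasiregular maps and branched covering maps}, J. Analyse Math. 36 (1979).

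\bibitem{Montesinos} J. M. Montesinos-Amilibia, \emph{Uncountably many wild knots whose cyclic branched covering are $S^3$}, Rev. Mat. Complut. 16 (2003).

\bibitem{Nadler} S. B. Nadler, Jr., \emph{Continuum Theory: An Introduction}, Marcel Dekker, 1992.

\bibitem{Reddy} W. L. Reddy, \emph{Montgomery--Samelson coverings on spheres}, Michigan Math. J. 17 (1970).

\bibitem{Rickman} S. Rickman, \emph{Quasiregular Mappings}, Springer, 1993.

\bibitem{RS} C. P. Rourke and B. J. Sanderson, \emph{Introduction to Piecewise-Linear Topology}, Springer, 1972.

\bibitem{Sarvas} J. Sarvas, \emph{The Hausdorff dimension of the branch set of a quasiregular mapping}, Ann. Acad. Sci. Fenn. Ser. A I Math. 1 (1975).

\bibitem{ST} P. D. Seymour and R. Thomas, \emph{Call routing and the ratcatcher}, Combinatorica 14 (1994).

\bibitem{TV} C. Thomassen and A. Vella, \emph{Graph-like continua, augmenting arcs, and Menger's theorem}, Combinatorica 28 (2008).

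\bibitem{Vaisala} J. V\"ais\"al\"a, \emph{Discrete open mappings on manifolds}, Ann. Acad. Sci. Fenn. Ser. A I 392 (1966).

\end{thebibliography}

\end{document}
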